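\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\sN}{\mathsf N}
\newcommand{\sE}{\mathsf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hav}[1]{\langle #1\rangle^{\mathrm{hom}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\title[Spin correlations in the quasi-periodic Ising model]{Spin correlations in the 2d quasi-periodic Ising model and the sharp Harris-Luck threshold}
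\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, at and near the critical point, the spin correlations of the 2D Ising model with weak quasi-periodic couplings are asymptotically those of a translation invariant model, multiplied by a quasi-periodic amplitude for each spin. In particular the critical two-point function decays with exponent $1/4$, the magnetization vanishes with exponent $1/8$ and the correlation length diverges with exponent $1$, without logarithmic corrections. This extends the theorem of Gallone and Mastropietro on the energy correlations, for which we also obtain exponential, in place of stretched exponential, decay off criticality. Any number of frequencies is allowed, and the modulation need only be of class $C^s$ with $s$ larger than their Diophantine exponent. For smaller $s$ the conclusion fails for a generic modulation, however weak.
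\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quasi-periodic disorder and the Harris-Luck criterion}
Near a continuous phase transition, the singularities of the thermodynamic functions are expected to be insensitive to most details of the interaction. The two-dimensional Ising model is the case in which this can be tested most precisely. By the exact solution \cite{O,Y,MW}, the specific heat diverges logarithmically, the correlation length diverges with exponent $\nu=1$, the magnetization vanishes with exponent $1/8$, and the critical spin correlation decays with exponent $\eta=1/4$.

A heuristic criterion for the stability of these values was given by Harris \cite{H} for random couplings and by Luck \cite{L} for aperiodic ones. Since $\nu=1$, a uniform change of the couplings of size $1/L$ becomes visible on the scale $L$. The disorder should then be irrelevant if its average on the scale $L$ fluctuates much less than $1/L$, and relevant if it fluctuates much more. Take a quasi-periodic modulation of class $C^s$ whose frequencies have Diophantine exponent $\tau$. The harmonics surviving a smooth average on the scale $L$ have order at least $L^{1/\tau}$, hence size at most $L^{-s/\tau}$. One therefore expects all the Onsager exponents for $s>\tau$, and a different behavior for $s<\tau$.

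The first rigorous confirmation is due to Gallone and Mastropietro \cite{GM}. For a weak analytic modulation, with one Diophantine frequency in each direction, they proved that the critical energy correlation decays as $|x|^{-2}$ with a quasi-periodic amplitude. Off criticality they found a stretched exponential bound, and remarked that the decay should be exponential. Their analysis concerns observables which are local in the fermionic variables, and so does not cover the spins.

In this paper we prove the prediction for the spin correlations, the magnetization and the correlation length at weak disorder, in the whole range $s>\tau$. We also prove that it fails for $s<\tau$.

\subsection{Main result}
We consider on $\ZZ^2$ the formal Hamiltonian
\[
\mathcal H=-\sum_{x}\sum_{j=0,1}J^{(j)}_x\sigma_x\sigma_{x+\mathbf e_j},\qquad \mathbf e_0=(1,0),\quad \mathbf e_1=(0,1),
\]
with the following data.
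\begin{enumerate}
\item The couplings are $J^{(j)}_x=J^{(j)}\big(1+\lambda\phi^{(j)}(\theta_x)\big)$, where $J^{(j)}>0$, $\theta_x=\theta+\Omega x$, $\theta\in\TT^d=\RR^d/\ZZ^d$ and $\Omega$ is a real $d\times2$ matrix.
\item The modulation $\phi=(\phi^{(0)},\phi^{(1)})$ lies in the unit ball of the H\"older space $C^s(\TT^d;\RR^2)$, $s>0$.
\item The \emph{Diophantine exponent} $\tau(\Omega)\in(0,\infty]$ is the infimum of the $\tau$ for which, for some $c>0$,
\begin{equation}\label{dio}
\dist(\Omega^\top n,\ZZ^2)\ge c|n|^{-\tau}\qquad\forall n\in\ZZ^d\setminus\{0\}.
\end{equation}
\end{enumerate}
We denote by $\av\cdot_\beta$ the infinite volume state with plus boundary conditions, and by a semicolon the covariance. We set $\sigma_A=\prod_{x\in A}\sigma_x$ and
\[
S_\beta(x,j;y,j')=\av{\sigma_x\sigma_{x+\mathbf e_j};\sigma_y\sigma_{y+\mathbf e_{j'}}}_\beta .
\]
A \emph{homogeneous model} is a translation invariant ferromagnet with couplings on the horizontal bonds, the vertical bonds and at most one of the two families of diagonals. This is the exactly solvable anisotropic model on the triangular lattice. We write $a\asymp b$ for $cb\le a\le Cb$.

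\begin{theorem}\label{main}
Let $s>\tau(\Omega)$ and $0<\delta<\min\{1,s/\tau(\Omega)-1\}$. There exist $\lambda_0,\mu_0,c,C>0$ such that, for $|\lambda|\le\lambda_0$, there are an inverse temperature $\beta_c=\beta_c(\lambda)$, analytic in $\lambda$, a Euclidean norm $|\cdot|_\lambda$ on $\RR^2$ and continuous functions $Z_0,Z_1,\zeta:\TT^d\to(0,\infty)$ for which the following holds, uniformly in $\theta$. Put $\mu=\min\{1,|\beta-\beta_c|\}$.
\begin{enumerate}
\item For $x\ne y$ and all $\beta>0$,
\begin{align}
S_{\beta_c}(x,j;y,j')&=\frac{Z_j(\theta_x)Z_{j'}(\theta_y)}{|x-y|_\lambda^2}+O(|x-y|^{-2-\delta}),\label{en1}\\
|S_\beta(x,j;y,j')|&\le C|x-y|^{-2}e^{-c\mu|x-y|}.\label{en2}
\end{align}
For $0<\mu\le\mu_0$ one has $\sum_{y,j'}S_\beta(x,j;y,j')\asymp|\log\mu|$.
\item For $\mu\le\mu_0$ there is a homogeneous model $\hav\cdot_\beta$, whose couplings are within $C|\lambda|$ of the unperturbed ones, such that
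\begin{equation}\label{comp}
e^{-C|\lambda||A|}\le\frac{\av{\sigma_A}_\beta}{\hav{\sigma_A}_\beta}\le e^{C|\lambda||A|}
\qquad\text{whenever}\qquad\hav{\sigma_A}_\beta>\exp(-\mu^{-\delta/50}).
\end{equation}
At $\beta_c$ the condition means that $|A|$ is even. For such sets, with $|A|$ fixed,
\begin{equation}\label{ampl}
\av{\sigma_A}_\beta=(1+o(1))\,\hav{\sigma_A}_\beta\prod_{x\in A}\zeta(\theta_x)
\end{equation}
as $\mu\to0$ (the value $\mu=0$ is allowed) and the distances between the points of $A$ diverge.
\item There are $c_1,c_2>0$ such that
\begin{align}
\av{\sigma_x\sigma_y}_{\beta_c}&=(c_1+o(1))\,\zeta(\theta_x)\zeta(\theta_y)\,|x-y|_\lambda^{-1/4},&&|x-y|\to\infty,\label{eta}\\
\av{\sigma_x}_\beta&=(c_2+o(1))\,\zeta(\theta_x)\,(\beta-\beta_c)^{1/8},&&\beta\downarrow\beta_c.\label{mag}
\end{align}
For $\beta_c-\mu_0\le\beta<\beta_c$,
\begin{equation}\label{nu}
\av{\sigma_x\sigma_y}_\beta\le Ce^{-c\mu|x-y|},\qquad \sum_y\av{\sigma_x\sigma_y}_\beta\asymp\sum_y\hav{\sigma_0\sigma_y}_\beta .
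\end{equation}
The rate has the correct order: for some $y=y(\beta)\ne0$ one has $\av{\sigma_x\sigma_{x+ny}}_\beta\ge e^{-C\mu n|y|}$ for all $x$ and all $n\ge1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{sharp}
Let $0<s<\tau(\Omega)\le\infty$ and $0<|\lambda|\le1/2$. For all $\phi$ outside a meagre subset of the unit ball of $C^s$, there are no $\beta_c,C>0$ such that
\begin{equation}\label{ons}
\av{\sigma_x\sigma_y}_{\beta_c}\ge C^{-1}|x-y|^{-C},\qquad \av{\sigma_x\sigma_y}_{\beta}\le Ce^{-(\beta_c-\beta)|x-y|/C}
\end{equation}
for all $\theta$, all $x\ne y$ and all positive $\beta\in[\beta_c-1/C,\beta_c]$. In particular item (3) of Theorem \ref{main} fails.
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item The model of \cite{GM} corresponds to $d=2$, $\Omega=\mathrm{diag}(\omega_0,\omega_1)$ and $\phi$ analytic. In that case any $\delta<1$ is allowed in \eqref{en1}, in place of $1/4$, and \eqref{en2} replaces the bound $Ce^{-c\sqrt{\mu|x-y|}}$. For almost every $(\omega_0,\omega_1)$ one has $\tau(\Omega)=1$, so that any $s>1$ is enough.
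\item In \cite{GM} the thermodynamic limit is taken along periodic approximants. This gives the same energy correlations; see the end of Section \ref{sec:energy}.
\item We do not treat the endpoint $s=\tau(\Omega)$, and we have not been able to remove the smallness of $\lambda$. A different universality class is expected when the modulation makes the couplings vanish \cite{CCL}. The case of strong, smooth and strictly positive couplings remains open.
\end{enumerate}
\end{remark}

\subsection{Sketch of the proof}
The partition function is a Gaussian Grassmann integral whose action is a lattice Dirac operator $D$. Inserting $\sigma_A$ amounts to twisting $D$ along lines ending on $A$ (Section \ref{sec:grass}).

In Section \ref{sec:rg} we analyze $D$ by a Renormalization Group. Instead of expanding in graphs, we follow two norms of the effective potential. The $C^s$ norm stays bounded. By \eqref{dio}, the sup norm on the scale $L$ is then $O(L^{-1-\delta})$, which beats the size $L$ of the propagator. Only three numbers survive at large distances: a mass, and the two parameters of a conformal structure. We join the quasi-periodic model to a homogeneous one by a path of ferromagnetic couplings $K(u)$ along which these three numbers are constant. The diagonal bonds supply the third parameter needed for this.

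The estimates on $D^{-1}$ give the energy correlations (Section \ref{sec:energy}). For the spins (Section \ref{sec:spin}) we start from
\[
\frac{d}{du}\log\av{\sigma_A}=\frac12\Tr[\dot DR],
\]
where $R$ is the difference between the twisted and the untwisted propagator. A maximum principle shows that $R=O(r^{-1+\e})$ at distance $r$ from $A$. This is far from summable. However $R$ solves the Dirac equation in both variables, so $\dot D$ can be replaced by the derivative of the effective potential on a scale $L$ slightly smaller than $r$. Along our path this derivative is smaller than $1/r$ by a power of $r$. The sum over the scales then converges, and is dominated by the neighborhoods of the points of $A$, which produce the amplitudes $\zeta$.

\subsection{Comparison with previous results}
The closest work is \cite{GM}, which builds on the fermionic Renormalization Group for quasi-periodic systems, see \cite{BGM}. We take from it the scheme of Section \ref{sec:rg}: decomposition in momentum shells, renormalization of the resonant terms, and use of the Diophantine condition for the others. The two-norm estimate, which gives the sharp regularity, and the analysis of the spins are new here.

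On the square lattice, the scaling limit of the spin correlations was obtained by Chelkak, Hongler and Izyurov \cite{CHI}. It was extended to isoradial graphs in \cite{CIM}, and to critical doubly periodic graphs by Mahfouf \cite{M1}. In the periodic case the exponent $1/8$ is obtained there up to $o(1)$, which leaves room for logarithmic corrections. From this literature we borrow the twisted fermions, Smirnov's primitive of the square \cite{Sm}, its maximum principle on general graphs \cite{Ch}, and the idea of proving a priori bounds by rescaling and contradiction.

Differentiating a correlation along a path of couplings is a classical tool in near-critical percolation, see \cite{DM}. A continuous deformation of the couplings was used in \cite{M2} for near-critical random bond Ising models. Two recent preprints treat different perturbations: \cite{OA1} the interfaces for weak independent bond disorder, and \cite{OA2} the spin and energy correlations for weak square-symmetric multispin interactions. We do not use them.

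\section{Grassmann representation}\label{sec:grass}

For $l\in\ZZ$ let $b_l\in\{-1,0,1\}^2$ be the vector of argument $\pi l/4$. We allow a coupling $K_e$, which includes the factor $\beta$, on every bond $e=\{x,x+b_l\}$. We write $t_e=\tanh K_e$ and $\sigma_e=\sigma_x\sigma_{x+b_l}$. The couplings are called \emph{planar} if they are bounded, non-negative, positive on the horizontal and vertical bonds, and zero on one of the two families of diagonals. Faces are those of the graph $\{e:K_e>0\}$.

We use the Griffiths inequalities $\av{\sigma_A}\ge0$, $\av{\sigma_A;\sigma_{A'}}\ge0$, and the Simon-Lieb inequality \cite{Si,Li}: if $\Lambda$ is a box centered at $x$, $\partial\Lambda$ is its inner boundary and $y\notin\Lambda$, then
\begin{equation}\label{simon}
\av{\sigma_x\sigma_y}\le\sum_{z\in\partial\Lambda}\av{\sigma_x\sigma_z}^{\rm free}_\Lambda\av{\sigma_z\sigma_y}.
\end{equation}
Being an infimum of finite volume quantities, $\av{\sigma_A}$ is upper semicontinuous under pointwise convergence of the couplings. In particular it is right continuous in $\beta$.

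\subsection{The twisted propagator}
A \emph{field} is a real function $\psi(x,l)$ with $\psi(x,l+8)=-\psi(x,l)$. It has eight components per site, one for each half-bond. We define
\[
(\sN\psi)(x,l)=\psi(x,l-1),\qquad(\sE\psi)(x,l)=\psi(x+b_l,l+4),
\]
\begin{equation}\label{D}
D=D(K)=D^\circ-t\sE,\qquad D^\circ=(1-\sN)(1+\sN)^{-1},
\end{equation}
where $t$ multiplies a half-bond of $e$ by $t_e$. We have $\sN^8=\sE^2=-1$, and $D$ is antisymmetric. For $0\le l,l'\le7$, the entries of $D^\circ$ are $(-1)^{l-l'}\sgn(l-l')$ and those of its inverse are $\sgn(l-l')$. All the principal Pfaffians of even order of these two matrices equal $\pm1$.

In a finite box, with $t_e=0$ on the bonds leaving it, let $\Xi_t(A)=\sum_{\partial P=A}\prod_{e\in P}t_e$. Here $P$ is a set of bonds and $\partial P$ is the set of its sites of odd degree. One has $(\sE(D^\circ)^{-1}\psi)(x,l)=\sum_{|i|\le3}\psi(x+b_l,l+i)$. Hence conjugation by $e^{\ii\pi l/8}$ turns $t\sE(D^\circ)^{-1}$ into the Kac-Ward transition matrix, and the Kac-Ward formula \cite{KW,KLM,CCK} reads
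\begin{equation}\label{KW}
\det D=\Xi_t(\emptyset)^2 .
\end{equation}
It holds for arbitrary weights on a planar graph. It also holds for a graph drawn with crossings, provided that each $P$ carries the sign $(-1)^{\#\text{crossings of }P}$.

Given a set $\gamma$ of horizontal and vertical bonds, let $D^\gamma$ be obtained from $D$ by replacing $t_e$ with $1/t_e$ on $\gamma$. We only use sets $\gamma$ which, outside a bounded region, are empty or coincide with a half-line. Put $D_e=\partial D/\partial K_e$.

\begin{lemma}\label{lem:F}
Let $K$ be planar. For every $\gamma$ such that $A=\partial\gamma$ has $\av{\sigma_A}>0$, there is an antisymmetric kernel $F^\gamma$ with $D^\gamma F^\gamma=1$, whose entries satisfy
\begin{equation}\label{Fbound}
|F^\gamma(x,y)|\le\frac{\av{\sigma_A\sigma_x\sigma_y}}{\av{\sigma_A}}\le\min\Big\{\frac1{\av{\sigma_A}},\frac1{\av{\sigma_x\sigma_y}}\Big\}.
\end{equation}
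Moreover, for $e\notin\gamma$ and $e'\neq e$ in the planar lattice,
\begin{equation}\label{deriv}
\frac{\av{\sigma_A;\sigma_e}}{\av{\sigma_A}}=\frac12\Tr\big[D_e(F^\gamma-F^\emptyset)\big],\qquad
\av{\sigma_e;\sigma_{e'}}=-\frac12\Tr\big[F^\emptyset D_eF^\emptyset D_{e'}\big].
\end{equation}
\end{lemma}
\begin{proof}
Take a large box and put $t_e=1$ along its boundary. If $|A|$ is odd, add to $A$ the site where $\gamma$ reaches the boundary. The correlation with plus boundary conditions is then $\Xi_t(A)/\Xi_t(\emptyset)$. The bijection $P\mapsto P\triangle\gamma$ and \eqref{KW} give $\Xi_t(A)=|\Pf D^\gamma|\prod_{e\in\gamma}t_e$. Let $F^\gamma=(D^\gamma)^{-1}$. Then \eqref{deriv} follows by differentiating the logarithms.

An entry of $F^\gamma(x,y)\Pf D^\gamma$ is, up to sign, the Pfaffian of $D^\gamma$ with one half-bond removed at $x$ and one at $y$. Expand it in the bond weights. The coefficient of a set $P$ of bonds is a product of principal Pfaffians of $D^\circ$, so it is $\pm1$ if $\partial P=\{x\}\triangle\{y\}$ and $0$ otherwise. This proves the first inequality in \eqref{Fbound}; the second follows from the Griffiths inequality. Finally let the box grow along a subsequence on which the countably many kernels converge pointwise.
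\end{proof}

\subsection{The maximum principle}
Given a field $\psi$, let $X=(1+\sN)^{-1}\psi$, and attach $X(x,l)$ to the sector at $x$ between $b_l$ and $b_{l+1}$. With $\vartheta_e=2\arctan t_e$ one has $(1-t\sE)^{-1}(1+t\sE)=\cos\vartheta+\sin\vartheta\,\sE$. Hence $D\psi=0$ on both halves of $e=\{x,x+b_l\}$ if and only if, for both orientations of $e$,
\begin{equation}\label{prop}
X(x,l)=\cos\vartheta_e\,X(x,l-1)+\sin\vartheta_e\,X(x+b_l,l+3).
\end{equation}
If $K_e>0$, the first and the last of these sectors lie in the face on the left of $e$, and the middle one in the face on its right. If $K_e=0$, then $X(x,l)=X(x,l-1)$.

Twisting $e$ changes the sign of $\cos\vartheta_e$. So changing $\gamma$ by the boundary of a set of faces amounts to changing the sign of $X$ in these faces. In particular, for a given $\partial\gamma$, \emph{the value $F^\gamma(x,y)$ does not depend on $\gamma$, as long as $\gamma$ avoids a fixed ball containing $x$, $y$ and their neighbors}.

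The two relations \eqref{prop} of a bond express two of its four sectors as a rotation of the other two. Therefore, wherever $D^\gamma\psi=0$, the rule
\[
H(\text{face containing the sector }(x,l))-H(x)=X(x,l)^2
\]
defines locally a function $H$ on sites and faces, up to a constant. For $e\notin\gamma$,
\begin{equation}\label{current}
H(\text{left face})-H(\text{right face})=X(x,l)^2-X(x,l-1)^2=t_e\,\psi(x,l)\,\psi(x+b_l,l+4).
\end{equation}
The next lemma is a version of the maximum principle of \cite{Ch}.

\begin{lemma}\label{lem:max}
Let $K$ be planar and $D^\gamma\psi=0$ in the region considered.
\begin{enumerate}
\item If $H$ at a face is not smaller than at the adjacent faces, then all these values are equal.
\item Suppose that $x\notin\partial\gamma$, or that $X(x,l)=0$ for some $l$. If $H(x)$ is not larger than $H$ at the adjacent sites, then all these values are equal.
\item If $\psi$ is a column of $F^\gamma(\cdot,y)$, then $H$ is single valued outside a bounded neighborhood of $y$. For $r\ge C$, its supremum at distance $\ge r$ from $y$ is at most its maximum at distance in $[r-C,r+C]$.
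\end{enumerate}
\end{lemma}
\begin{proof}
Write \eqref{prop} as $X_1=\cos\vartheta\,X_2+\sin\vartheta\,X_3$.

(1) Going once around the face changes $l$ by $\pm8$, so $X_1X_3\le0$ on one of its bonds. There $|\cos\vartheta||X_2|=|X_1|+\sin\vartheta\,|X_3|$, while $|X_2|\le|X_1|$ by hypothesis. As $|\cos\vartheta|<1$, we get $X_1=X_2=X_3=0$. Then $X_1X_3=0$ on the next bond, and the argument continues around the face.

(2) As $X(x,l+8)=-X(x,l)$, in both cases there is an $l$ with $\cos\vartheta\,X_1X_2\le0$. If the corresponding coupling is zero, then $X_1=X_2=0$. Otherwise $\sin\vartheta\,|X_3|=|X_1|+|\cos\vartheta||X_2|$, $|X_3|\le|X_1|$ and $\sin\vartheta<1$, so that $X_1=X_2=X_3=0$. The argument continues around $x$.

(3) In a finite box the proof of (1) applies also to the outer face. The graph together with its outer face is a sphere, which remains simply connected when a disc around $y$ is removed. Hence $H$ is single valued. The inequality follows from (1), because $H$ at a site is at most $H$ at an incident face. Both properties pass to the limit.
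\end{proof}

\subsection{Constant couplings}
For $K=(K_0,\dots,K_3):\TT^d\to\RR^4$, the bond $\{x,x+b_l\}$ is given the coupling $K_l(\theta_x)$. Let $K^0=\beta_c(0)(J^{(0)},0,J^{(1)},0)$ be Onsager's critical point. For constant $K$, let $\hat D(k)=\sum_zD(0,z)e^{\ii k\cdot z}$ and write
\[
\det\hat D(k)=\Pi(K)^2+q_K(k)+O(|k|^4),
\]
where $\Pi=\pm\Pf\hat D(0)$, $\Pi(0)=1$ and $q_K$ is a quadratic form. If $K_3=0$, the determinant is the classical one of the triangular lattice \cite{Ho,St}: with indices in $\{0,1,2\}$,
\begin{equation}\label{det}
\begin{gathered}
\det\hat D(k)=\Pi^2+2\sum_{l}t_l\prod_{l'\ne l}(1-t_{l'}^2)\,(1-\cos k\cdot b_l),\\
\Pi=1+t_0t_1t_2-\sum_lt_l-\sum_{l<l'}t_lt_{l'}.
\end{gathered}
\end{equation}
The case $K_1=0$ follows by reflection. These two cases determine the first variations $\Pi',q'$ at $K^0$ in any direction $K'\in\RR^4$. With $\cF=\{K\in\RR^4:K_3=-K_1\}$ we find
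\begin{equation}\label{nondeg}
q'\in\RR q_{K^0}\ \Rightarrow\ K'_1=K'_3;\qquad q'\in\RR q_{K^0},\ \Pi'=0,\ K'\in\cF\ \Rightarrow\ K'=0 .
\end{equation}
Indeed the coefficient of $k_0k_1$ in $q'$ is a non-zero multiple of $K'_1-K'_3$. If $K'_1=K'_3=0$, then $\Pi'=0$ forces $K'_0,K'_2$ to have opposite signs. On the other hand $q'\in\RR q_{K^0}$ says that $\sinh2K_0/\sinh2K_2$ is stationary, which forces equal signs.

\section{Integration of critical modes}\label{sec:rg}

\subsection{Multiscale decomposition}
Put $\tau=s/(1+\delta)$, so that \eqref{dio} holds, and $p=\lceil20/\delta\rceil$. An operator on fields is \emph{covariant} if its kernel has the form $O(x,y)=o(\theta_x,y-x)$. For $j\ge0$ we define
\[
\|O\|_j=\sum_z(1+2^{-j}|z|)^p\sup_\theta|o(\theta,z)|,\qquad
\tn O_j=\sum_z(1+2^{-j}|z|)^p\|o(\cdot,z)\|_{C^s},
\]
using the operator norm for matrices. These norms decrease with $j$ and are invariant under transposition. The first is submultiplicative and dominates the norm on $\ell^2$. The product inequality in H\"older spaces gives
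\begin{equation}\label{tame}
\tn{OO'}_j\le C\big(\tn O_j\|O'\|_j+\|O\|_j\tn{O'}_j\big).
\end{equation}

Let $\bar O$ be the translation invariant operator obtained by averaging over $\theta$. If $\hat O$ is its symbol, the \emph{local part} $\cL O$ is the operator with symbol $\hat O(0)+\sum_i\partial_i\hat O(0)\sin k_i$. Let $\chi:\RR^2\to[0,1]$ be smooth and even, equal to $1$ for $|k|\le1/2$ and to $0$ for $|k|\ge1$. Let $P_j$ have symbol $\chi(2^jk)$ for $j\ge1$, and $P_0=P_{-1}=1$. Then $P_iP_j=P_j$ for $i<j$.

\begin{lemma}\label{lem:three}
For every covariant $O$,
\begin{align}
\|P_{j-1}(O-\bar O)P_{j-1}\|_j&\le C2^{-(1+\delta)j}\tn O_j,\label{nonres}\\
\|P_{j-1}(\bar O-\cL O)P_{j-1}\|_j&\le C4^{i-j}\|O\|_i\qquad(i\le j),\label{ren}\\
\|P_{j-1}(\cL O)P_{j-1}\|_j&\le C2^{i-j}\|O\|_i\qquad(i\ge j).\label{loc}
\end{align}
\end{lemma}
\begin{proof}
The $n$-th harmonic of $O$ shifts the momentum by $2\pi\Omega^\top n$. By \eqref{dio}, the kernel in \eqref{nonres} has no harmonic with $|n|\le N=c2^{j/\tau}$. By Jackson's inequality, a function with this property satisfies $\|f\|_\infty\le CN^{-s}\|f\|_{C^s}$.

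The other two bounds follow from Taylor's formula, since each discrete derivative of the kernel of $P_{j-1}$ gains $2^{-j}$. Indeed the shift by $z$ minus its local part, composed with $P_{j-1}$, has norm at most $C\max\{(2^{-j}|z|)^2,(2^{-j}|z|)^p\}$. The local part itself, composed with $P_{j-1}$, has norm at most $C(1+2^{-j}|z|)$.
\end{proof}

Let $\Sigma$ be a small neighborhood of $K^0$ in the analytic surface $\{K\in\cF:\Pi(K)=0\}$. We expand around $D_*=D(K^*)$, with $K^*\in\Sigma$ to be chosen. By \eqref{det}, $|\det\hat D_*(k)|\asymp|k|^2$ on $[-\pi,\pi]^2$. So the antisymmetric matrix $\hat D_*(0)$ has a two-dimensional kernel, its adjugate vanishes, and $|\partial^\alpha\hat D_*(k)^{-1}|\le C_\alpha|k|^{-1-|\alpha|}$. The propagators
\[
g_j=(P_j-P_{j+1})D_*^{-1},\qquad g_{<j}=\sum_{i<j}g_i=(1-P_j)D_*^{-1}
\]
therefore satisfy $g_j=P_{j-1}g_jP_{j-1}$ and
\begin{equation}\label{single}
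\|g_j\|_j\le C2^j,\qquad|g_j(z)|+2^j|\nabla g_j(z)|\le C2^{-j}(1+2^{-j}|z|)^{-p}.
\end{equation}
These bounds hold also for $K^*$ in the complexification of $\Sigma$.

\subsection{Bounds}
In the next lemma $V'$ is a given perturbation, $V$ is the same perturbation with a local counterterm, and $v_j$ is the effective potential on the scale $2^j$.

\begin{lemma}\label{lem:flow}
Let $V'$ be covariant and antisymmetric, with $\eta=\tn{V'}_0$ small. The system
\begin{equation}\label{flow}
\begin{gathered}
v_j=P_{j-1}\Big(V+\sum_{i<j}\Delta_i\Big)P_{j-1},\qquad V=V'-\cL V'-\sum_{i\ge0}\cL\Delta_i,\\
\Delta_j=-v_j\Gamma_jv_j,\qquad\Gamma_j=g_j(1+v_jg_j)^{-1}
\end{gathered}
\end{equation}
has a unique solution with $\|v_j\|_j\le C\eta2^{-(1+\delta)j}$ and $\tn{v_j}_j\le C\eta$ for all $j\ge 0$. It is antisymmetric and analytic in $(K^*,V')$, the bounds hold for complex values of the parameters, and $V=V'-\cL V'+O(\eta^2)$.
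\end{lemma}
\begin{proof}
Use the norm $\|v\|=\sup_j(2^{(1+\delta)j}\|v_j\|_j+\tn{v_j}_j)$ on sequences. If $\|v\|$ is small, then $\|v_jg_j\|_j\le C\|v\|2^{-\delta j}$. The Neumann series and \eqref{tame} give
\[
\|\Delta_j\|_j\le C\|v\|^22^{-(1+2\delta)j},\qquad\tn{\Delta_j}_j\le C\|v\|^22^{-\delta j}.
\]
Hence $\sum_i\cL\Delta_i$ converges, and the right side of the equation for $v_j$ has norm $\tn\cdot_j$ at most $C(\eta+\|v\|^2)$. By \eqref{nonres}, its oscillating part has norm $\|\cdot\|_j$ at most $C(\eta+\|v\|^2)2^{-(1+\delta)j}$. Its mean is
\[
P_{j-1}\Big(\bar V'-\cL V'+\sum_{i<j}(\bar\Delta_i-\cL\Delta_i)-\sum_{i\ge j}\cL\Delta_i\Big)P_{j-1}.
\]
By \eqref{ren}, \eqref{loc} and $\delta<1$, the norm of the mean is at most
\[
C\eta4^{-j}+C\|v\|^2\sum_{i\ge0}\min\{4^{i-j},2^{i-j}\}2^{-(1+2\delta)i}\le C(\eta+\|v\|^2)2^{-(1+\delta)j}.
\]
So \eqref{flow} expresses $v$ as a bounded linear function of $V'$ plus an analytic term which is $O(\|v\|^2)$. The analytic implicit function theorem concludes the proof.
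\end{proof}

Starting from $V_0=V$ and $W_0=w_0=1$, define
\[
V_{j+1}=V_j(1-\Gamma_jV_j),\qquad W_{j+1}=W_j(1-\Gamma_jV_j),\qquad w_{j+1}=w_j(1-\Gamma_jv_j).
\]
Since $\Gamma_j=P_{j-1}\Gamma_jP_{j-1}$, induction gives $P_{j-1}V_jP_{j-1}=v_j$ and $W_jP_{j-1}=w_jP_{j-1}$. It follows that $1-\Gamma_jV_j=(1+g_jV_j)^{-1}$. With $G_j=W_jg_{<j}$ we get
\begin{equation}\label{ident}
W_j=(1+g_{<j}V)^{-1},\qquad V_j=VW_j,\qquad G_{j+1}-G_j=w_j\Gamma_jw_j^\top .
\end{equation}
Lemma \ref{lem:flow} and \eqref{tame} give
\begin{equation}\label{wbound}
\|w_{j+1}-w_j\|_j\le C\eta2^{-\delta j},\qquad\tn{w_j}_j\le C2^j,\qquad\|G_j\|_j\le C2^j .
\end{equation}
Thus the row sums $\sum_yw_j(x,y)$ converge, at the rate $2^{-\delta j}$, to a matrix $w(\theta_x)=1+O(\eta)$. The functions $w$ obtained for different $(K^*,V')$ are equicontinuous.

We now add a mass. Let $M_0=\partial_{K_0}\hat D(0)$, computed at $K^0$. Let $M=M_0+O(\eta)$ be the antisymmetric matrix such that $\int w^\top Mw\,d\theta=M_0$; it is analytic in $(K^*,V')$. For small real $m$ we set
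\[
\cD=D_*+V+mM,\qquad\xi=1/|m|\in(0,\infty].
\]
If $2^j\le c_0\xi$, with $c_0$ small, we can define
\begin{gather*}
W_j^m=(1+mG_jM)^{-1}W_j=\big(1+g_{<j}(V+mM)\big)^{-1},\\
V_j^m=(V+mM)W_j^m,\qquad G_j^m=W_j^mg_{<j},\qquad Q_j=W_j^mP_j .
\end{gather*}
The operators $V_j^m$ and $G_j^m$ are antisymmetric, $\|Q_j\|_j\le C$, $\|G_j^m\|_j\le C2^j$, and
\begin{equation}\label{Q}
\cD W_j^m=D_*+P_jV_j^m,\qquad Q_j=1-G_j^m\cD,\qquad Q_jQ_{j+1}=Q_{j+1}.
\end{equation}
The first two identities follow from $D_*g_{<j}=g_{<j}D_*=1-P_j$. The third follows from them and from $g_{<j}P_{j+1}=0$.

\begin{lemma}\label{lem:mass}
Let $r_j=2^{(1+\delta/2)j}$. If $|m|$ is small and $r_j\le\xi$, then
\[
\|P_{j-1}(V_j^m-mM_0)P_{j-1}\|_j\le Cr_j^{-1}2^{-\delta j/2},
\]
also for complex $V'$.
\end{lemma}
\begin{proof}
For small $m$ the condition implies $2^j\le c_0\xi$. By the resolvent identity, $V_j^m=V_j+mW_j^\top M(1+mG_jM)^{-1}W_j$. Hence
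\[
P_{j-1}V_j^mP_{j-1}=v_j+mP_{j-1}w_j^\top Mw_jP_{j-1}+O(m^22^j).
\]
Replace $w_j$ by $w_i$, with $i=\lfloor j/2\rfloor$, at the cost $O(|m|2^{-\delta i})$. Between the two cutoffs, the oscillating part of $w_i^\top Mw_i$ is $O(2^{i-j})$, by \eqref{nonres} and \eqref{wbound}. By Taylor's formula, its mean can be replaced by the value of its symbol at $k=0$, with an error $O(2^{i-j})$. This value is $M_0+O(2^{-\delta i})$. The total error is $O(2^{-(1+\delta)j}+|m|2^{-\delta j/2}+m^22^j)$, and $|m|\le1/r_j$.
\end{proof}

\subsection{The choice of the counterterms}
We now absorb the counterterm $V'-V$ into a change of variables and into the parameters $K^*,m$.

\begin{lemma}\label{lem:normal}
On a neighborhood $\cU$ of $K^0$ in $C^s(\TT^d;\RR^4)$ there is an analytic map $K\mapsto(U,K^*,m)$, equal to $(1,K^0,0)$ at $K^0$, with $U$ translation invariant and of range one, such that
\begin{equation}\label{normal}
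U^\top D(K)U=\cD=D_*+V+mM .
\end{equation}
Here $V$ and $M$ are constructed from $V'=U^\top D(K)U-D_*$. For constant $K$ the following holds.
\begin{enumerate}
\item $\Pi(K)$ is the product of $m$ and a negative analytic function. If $m=0$, then $q_K$ is proportional to $q_{K^*}$.
\item The differential of $(K^*,m)$ at $K^0$ is invertible on $\cF$, and vanishes on a vector $K'$ with $K'_1=K'_3=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the finite dimensional space of the local parts of antisymmetric operators. Write $U=1+Y$, where $Y=\cL Y$, and $D^0=D(K^0)$. Let $\mathcal N\subset\mathcal E$ be the image of $Y\mapsto\cL(Y^\top D^0+D^0Y)$. We restrict $Y$ to a subspace which is mapped isomorphically onto $\mathcal N$.

The codimension of $\mathcal N$ is at most $3$. Indeed, by a congruence (the Schur complement) we may assume that $\hat D^0(k)=\mathrm{diag}(\ii a\cdot k,B(k))+O(|k|^2)$. Here $B(0)$ is invertible and $a_0,a_1$ are real symmetric $2\times2$ matrices, with $\det(a\cdot k)$ a negative multiple of $q_{K^0}(k)$. Since $B(0)$ is invertible, $\mathcal N$ contains every element whose upper left block vanishes. That block ranges over a space of dimension $1+3+3$. In it, $\mathcal N$ contains the image of the map $y\mapsto(y^\top a_i+a_iy)_{i=0,1}$ on $2\times2$ matrices. This map is injective: if $a_0y$ and $a_1y$ are both antisymmetric, then $(a\cdot k)y=0$ for some real $k\ne0$, so $y=0$.

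If a variation of $\hat D^0$ has local part in $\mathcal N$, then $\Pi'=0$ and $q'\in\RR q_{K^0}$. In fact a congruence multiplies the determinant by a non-vanishing function, and a term $O(|k|^2)$ changes it by $O(|k|^3)$.

Equation \eqref{normal} says that the element $V'-V-mM$ of $\mathcal E$ vanishes. Its differential in $(Y,K^*,m)$ at the base point is
\[
\cL(Y^\top D^0+D^0Y)-\cL\big(\partial_KD\cdot{K^*}'\big)-m'M_0 .
\]
If this vanishes, the stationarity of the Pfaffian gives $m'=0$, because ${K^*}'$ is tangent to $\Sigma$ and $\partial_{K_0}\Pi\ne0$. Then ${K^*}'=0$ by \eqref{nondeg}, and $Y=0$. By the count of dimensions the differential is invertible, and the implicit function theorem applies.

For constant $K$ the symbols of the $\Gamma_j$ vanish near $k=0$. Hence $w=1$, $M=M_0$ and $\hat V(k)=O(|k|^2)$. Taking the Pfaffian of \eqref{normal} at $k=0$, and its determinant near $k=0$, gives (1). If the differential of $(K^*,m)$ vanishes on $K'$, then $\cL(\partial_KD\cdot K')\in\mathcal N$. So (2) follows from \eqref{nondeg}.
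\end{proof}

Our model has couplings $K_{\beta,\lambda}=\beta\big(J^{(0)}(1+\lambda\phi^{(0)}),0,J^{(1)}(1+\lambda\phi^{(1)}),0\big)$. By Lemma \ref{lem:normal}(1), $\partial_\beta m(K_{\beta,\lambda})>0$ near $(\beta_c(0),0)$. We define $\beta_c(\lambda)$ by the equation $m=0$. It is analytic in $\lambda$, and $|m|\asymp\mu$ for $\mu\le\mu_0$.

\begin{lemma}\label{lem:path}
For $\lambda$ and $\mu$ small there is a continuous, piecewise analytic path $K(u)$, $0\le u\le1$, of planar couplings in $\cU$, with $K(0)$ constant and $K(1)=K_{\beta,\lambda}$. Along it $(K^*,m)$ is constant and $\|\dot K\|_{C^s}\le C|\lambda|$. As $\beta\to\beta_c$, $K(u)$ converges for every $u$ and $\dot K(u)$ converges for almost every $u$.
\end{lemma}
\begin{proof}
Look for $K(u)=K_{\beta,u\lambda}+\kappa(0,1,0,1)+\nu$, with $\kappa\in\RR$ and $\nu\in\cF$. By Lemma \ref{lem:normal}(2), the requirement on $(K^*,m)$ determines an analytic function $\nu(u,\kappa,\beta)$. It satisfies $\nu(1,0,\beta)=0$, $|\partial_u\nu|\le C|\lambda|$ and $|\partial_\kappa\nu_1|\le1/2$, the last because $\partial_\kappa\nu_1$ vanishes at the base point. The diagonal couplings are $\kappa\pm\nu_1$. We take for $\kappa$ the unique small solution of $\kappa=|\nu_1(u,\kappa,\beta)|$. Then one of them vanishes and the other is non-negative.

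At the solution, $\nu_1$ has the sign of the analytic function $\nu_1(u,0,\beta)$. So $[0,1]$ splits into finitely many intervals on which $\kappa$ is analytic and the same family of diagonals vanishes. The convergence of $\dot K(u)$ is clear where $\nu_1(u,0,\beta_c)\ne0$. If this function vanishes identically, then $\kappa$ and $\dot\kappa$ tend to zero.
\end{proof}

The model $\hav\cdot_\beta$ of Theorem \ref{main} is the one with couplings $K(0)$.

\section{Energy-energy correlations}\label{sec:energy}

\subsection{The propagator}
Let $\Psi_*$ be an $8\times2$ matrix, continuous in $K^*$, whose columns span $\ker\hat D_*(0)$. Write $\Psi_*^\top\hat D_*(k)\Psi_*=\ii a\cdot k+O(|k|^2)$, and let $|z|_*^2$ be the quadratic form dual to $q_{K^*}$. The fundamental solution $\bar g(z)$ of $a\cdot\nabla$ on $\RR^2$ is a multiple of the adjugate of $a\cdot\nabla\log|z|_*$. It is a symmetric matrix, odd and homogeneous of degree $-1$ in $z$, and $\det\bar g(z)$ is a negative multiple of $|z|_*^{-2}$.

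We use the Combes-Thomas estimate \cite{CT}. If $D$ is bounded, has finite range and $\|D^{-1}\|_{\ell^2}\le C\xi$, then
\begin{equation}\label{CT}
\|1_{\Lambda}D^{-1}1_{\Lambda'}\|_{\ell^2}\le C'\xi e^{-c\dist(\Lambda,\Lambda')/\xi}\qquad\forall\Lambda,\Lambda'\subset\ZZ^2 .
\end{equation}
In this situation every bounded right inverse of $D$, such as $F^\emptyset$, equals $D^{-1}$.

\begin{lemma}\label{lem:G}
If $\cU$ is small enough and $K\in\cU$, there is an antisymmetric kernel $G$ with $DG=GD=1$ such that
\begin{gather}
|G(x,y)-\Psi(\theta_x)\bar g(x-y)\Psi(\theta_y)^\top|\le\frac C{|x-y|^{1+\delta}}+C|m|\log\Big(2+\frac\xi{|x-y|}\Big)\quad(x\ne y),\label{Gas}\\
|G(x,y)|\le C(1+|x-y|)^{-1}e^{-c|x-y|/\xi},\qquad\|G\|_{\ell^2}\le C\xi .\label{Gexp}
\end{gather}
The last term of \eqref{Gas} is absent for $m=0$. The functions $\Psi=\Psi_*+O(\|K-K^0\|_{C^s})$ are equicontinuous in $\theta$ and continuous in $K$.
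\end{lemma}
\begin{proof}
\emph{The gap.} Let $m\ne0$, and let $j$ be the largest integer with $r_j\le\xi$. For $\psi\in\ell^2$ put $f=P_j\psi$. The first two identities in \eqref{Q}, of which we transpose the first, give
\[
(D_*+P_jV_j^m)f=Q_j^\top\cD\psi,\qquad\psi=W_j^mP_{j-1}f+G_j^m\cD\psi .
\]
By Lemma \ref{lem:mass}, $P_jV_j^mf=mP_jM_0f+O(|m|2^{-\delta j/2}\|f\|)$. For small real $m'$, the determinant of $\hat D_*(k)+m'M_0$ is $\asymp m'^2+|k|^2$ and its adjugate is $O(|m'|+|k|)$. Since $|m|\chi(2^jk)+|k|\ge|m|$, the inverse of $D_*+mP_jM_0$ has norm at most $C\xi$. For small $m$, that is for large $j$, we get $\|f\|\le C\xi\|\cD\psi\|$, and then $\|\psi\|\le C\xi\|\cD\psi\|$. Being real and antisymmetric, $\cD$ is invertible. We put $G=U\cD^{-1}U^\top$.

\emph{The asymptotics.} Let now $J$ be the largest integer with $2^J\le c_0\xi$. From \eqref{Q} and its transpose,
\[
\cD^{-1}=G_J^m+Q_JG_J^m+Q_J\cD^{-1}Q_J^\top .
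\]
The entries of $Q_J$ are $O(4^{-J})$ and its rows have $\ell^2$ norm $O(2^{-J})$. So the last two terms have entries $O(|m|)$. For $m=0$ we define instead $\cD^{-1}=\lim_JG_J$ pointwise; it is an inverse because $Q_J\to0$ pointwise. By \eqref{ident}, $G_J^m$ is the sum over $j<J$ of
\[
(1+mG_{j+1}M)^{-1}\,w_j\,g_j(1+v_jg_j)^{-1}\,w_j^\top\,(1+mMG_j)^{-1}.
\]
Write $w_j=1+\sum_{i<j}(w_{i+1}-w_i)$. By \eqref{single} and \eqref{wbound}, the $i$-th increment acts on $g_j$ as multiplication by its row sum, with a relative error $O(2^{i-j}2^{-\delta i})$. Therefore the kernel of the displayed term is
\[
w(\theta_x)g_j(x,y)w(\theta_y)^\top+O\big((2^{-(1+\delta)j}+|m|)(1+2^{-j}|x-y|)^{1-p}\big).
\]
We sum over $j<J$ and add $\sum_{j\ge J}g_j=O(|m|)$. Near $k=0$, the symbol $\hat D_*^{-1}$ equals $\Psi_*(\ii a\cdot k)^{-1}\Psi_*^\top$ up to a term whose derivatives of order $n$ are $O(|k|^{-n})$. Hence $\sum_{j\ge0}g_j(x,y)=\Psi_*\bar g(x-y)\Psi_*^\top+O(|x-y|^{-2})$. This proves \eqref{Gas}, with $\Psi(\theta)=\sum_zU(0,z)w(\theta+\Omega z)\Psi_*$. It also proves \eqref{Gexp} for $|x-y|\le10\xi$.

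\emph{Large distances.} If $\varphi$ has finite support and $D\psi=0$ on it, then
\begin{equation}\label{repr}
\varphi\psi=G[D,\varphi]\psi .
\end{equation}
For $|x-y|>10\xi$ we apply this in both variables of $G$, with smooth cutoffs on the scale $\xi$. We obtain $G(x,y)=f_x^\top Gf_y$, where $f_x$ is supported within $2\xi$ of $x$ and has entries $O(\xi^{-2})$. Now \eqref{CT} gives \eqref{Gexp}.
\end{proof}

For planar $K\in\cU$ with $m\neq0$ we have $F^\emptyset=G$. Then \eqref{Gas} and \eqref{Fbound}, first with $A=\emptyset$ and then with any $A$, give
\begin{equation}\label{poly}
\av{\sigma_x\sigma_y}\ge\frac c{1+|x-y|},\qquad|F^\gamma(x,y)|\le C(1+|x-y|)\qquad\text{for }|x-y|\le c\xi .
\end{equation}

\subsection{The decay of the energy correlations}
We prove item (1) of Theorem \ref{main}. Let $0<\mu\le\mu_0$. The bound \eqref{en2} follows from \eqref{deriv} and \eqref{Gexp}. For $e=\{x,x+\mathbf e_j\}$, the antisymmetric matrix $\Psi^\top D_e\Psi$ has the form $z_j(\theta_x)\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. At $K^0$ the pair $(z_0,z_1)$ is a non-zero multiple of $(\partial_{K_0}\Pi,\partial_{K_2}\Pi)$. So $z_0$ and $z_1$ are non-zero and of the same sign throughout $\cU$. For $0<r=|x-y|\le\xi$, \eqref{deriv} and \eqref{Gas} give
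\[
S_\beta(x,j;y,j')=-z_j(\theta_x)z_{j'}(\theta_y)\det\bar g(x-y)+O\big(r^{-2-\delta}+|m|r^{-1}\log(2+\xi/r)\big).
\]
The sum of the errors over $y$ is bounded, and so is the contribution of $r>\xi$. This gives the logarithmic divergence. Letting $\beta\downarrow\beta_c$ gives \eqref{en1}, where $|\cdot|_\lambda$ is the norm $|\cdot|_*$ at $\beta_c$.

If $\mu\ge\mu_0$ and $\lambda_0$ is small, the unperturbed operator has a uniformly bounded inverse by \eqref{det}. The perturbation of $t$ is $O(\lambda)$ uniformly in $\beta$. So \eqref{en2} follows from \eqref{CT}. \qed

\smallskip
For $\beta\ne\beta_c$, the proof of Lemma \ref{lem:F} with free boundary conditions also produces a bounded inverse of $D$, hence the same $G$. So $\av{\sigma_e}$ and $\av{\sigma_e\sigma_{e'}}$ agree in the free and in the plus state. By the Griffiths inequalities, they agree with their limits along periodic approximants.

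\section{Spin correlations}\label{sec:spin}

\subsection{Bounds on the twisted propagator}
We first show that, below the correlation length, $H$ is close to a harmonic function.

\begin{lemma}\label{lem:limit}
Let $K_n\in\cU$ be planar, with arbitrary phases, and let $\ell_n\to\infty$ with $\ell_nm(K_n)\to0$. Let $\mathcal O\subset\RR^2$ be open and connected. Suppose that $\partial\gamma_n$ does not meet $\ell_n\mathcal O$, that $D(K_n)^{\gamma_n}\psi_n=0$ there, that the associated $H_n$ are single valued, and that $\psi_n(\ell_n\cdot)$ is locally uniformly bounded in $\mathcal O$.

Then, along a subsequence and up to additive constants, $\ell_n^{-1}H_n(\ell_n\cdot)$ converges locally uniformly to a function $h$, which is harmonic for some Euclidean structure on $\RR^2$. Moreover, locally uniformly,
\[
c|\psi_n(\ell_nz)|^2-o(1)\le|\nabla h(z)|\le C|\psi_n(\ell_nz)|^2+o(1).
\]
\end{lemma}
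\begin{proof}
The statement is local, so we can remove $\gamma_n$ by changing the signs of $X$. By \eqref{repr}, with a smooth cutoff on the scale $\ell_n$, and by \eqref{Gas},
\[
\psi_n(x)=\Psi_n(\theta_x)f_n(x/\ell_n)+o(1),
\]
where the $\RR^2$-valued functions $f_n$ are locally bounded in $C^2$. Let $f$ be a subsequential limit.

By \eqref{current}, the increment of $H_n$ from a face near $x$ to its translate by $\mathbf e_i$ is $f^\top\alpha_{i,n}(\theta_x)f+o(1)$. The symmetric matrices $\alpha_{i,n}$ are equicontinuous and do not depend on $\psi_n$. By \eqref{dio}, the points $\theta_x$ are equidistributed on large boxes, uniformly in $\theta$. Therefore the limit $h$ exists along a subsequence, and
\[
dh=\sum_{i=0,1}f^\top\alpha_if\,dx_i,\qquad\alpha_i=\lim_n\int\alpha_{i,n}\,d\theta .
\]
For $K=K^0$, \eqref{current} gives $(\alpha_0,\alpha_1)=\frac12(a_1,-a_0)$. As $\cU$ is small, $\det(\alpha\cdot k)\le-c|k|^2$ in general. A plane of indefinite quadratic forms on $\RR^2$ consists of the traceless forms for a suitable scalar product. So, after linear identifications of $f$ and $x$ with complex numbers, $dh=\mathrm{Re}(f^2dx)$.

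Every constant $f_0$ is also a limit of solutions: by \eqref{Gas}, it suffices to take a linear combination of the columns of $G(\cdot,y_n)$, with $\ell_n\ll|y_n|\ll1/|m(K_n)|$. Hence the forms $\mathrm{Re}((f+f_0)^2dx)$ are closed for all $f_0$. It follows that $f\,dx$ is closed. Thus $f$ is holomorphic, $h$ is harmonic and $|\nabla h|\asymp|f|^2$.
\end{proof}

From now on $\e=\delta/10$, the set $A$ is finite and non-empty, and $\rho(x)=1+\dist(x,A)$. Fix $\rho_0=100^{1/\e}$. We define
\[
R(y,x)=F^\gamma(y,x)-F^\emptyset(y,x)\qquad\text{if }\rho(x)\ge\rho_0\text{ and }|y-x|\le\rho(x)^{1-\e},
\]
and $R(y,x)=0$ otherwise. Here $\gamma$ is any set with $\partial\gamma=A$ which avoids the ball of radius $\rho(x)/2$ around $x$. In that ball $F^\gamma-F^\emptyset$ is annihilated by $D$ in both variables, and is bounded by $2/\av{\sigma_A}$. So, for any planar couplings with $\|D^{-1}\|_{\ell^2}\le C\xi$, quasi-periodic or not, \eqref{repr} and \eqref{CT} give
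\begin{equation}\label{far}
\av{\sigma_A}|R(y,x)|\le C\xi\rho(x)e^{-c\rho(x)/\xi}.
\end{equation}

\begin{lemma}\label{lem:R}
Let $K\in\cU$ be planar, $m\ne0$ and $\av{\sigma_A}\ge\exp(-\xi^{\e/4})$. Then
\[
|R(y,x)|\le C\rho(x)^{-1+\e},\qquad\text{and}\qquad|R(y,x)|\le C\rho(x)^{-5}\quad\text{if }\rho(x)\ge\xi^{1+\e/2},
\]
with $C$ independent of $A$.
\end{lemma}
\begin{proof}
The second bound follows from \eqref{far}. For the first we may assume $\rho(x)\le\xi^{1+\e/2}$. Put $r=\min\{\rho(x),\xi\}$ and
\[
N(\ell)=\max_{|y-x|\le\ell}|F^\gamma(y,x)-G(y,x)|.
\]
We claim that for every $L>1$ there is $C_L$ such that
\begin{equation}\label{doub}
C_L\le\ell\le r/C_L\quad\text{and}\quad N(2\ell)\le LN(\ell)\qquad\Longrightarrow\qquad N(\ell)\le C_L/\ell .
\end{equation}
Otherwise there is a sequence of counterexamples with $\ell\to\infty$, $\ell/r\to0$ and $\ell N(\ell)\to\infty$. Move $x$ to the origin, and apply Lemma \ref{lem:limit} to the column of $(F^\gamma-G)/N(\ell)$ in which the maximum is attained. We get a non-constant harmonic function $h$ on the disc of radius $2$.

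By \eqref{Gexp}, $G/N(\ell)\to0$ at distances of order $\ell$ from the origin. Hence the corresponding column of $F^\gamma/N(\ell)$ gives the same $h$ on the punctured disc. By Lemma \ref{lem:max}(3), $h(z)\le\max_{|z'|=b}h(z')$ whenever $0<b<|z|$. Letting $b\to0$, we see that $h$ has a maximum at the origin. This is a contradiction, and \eqref{doub} is proved.

Take $L=2^{6/\e}$ and $\ell_0=r^{1-\e/2}$, so that $\ell_0\ge\rho(x)^{1-\e}$. Suppose that $r$ is large and $N(\ell_0)>C_L/\ell_0$. Then \eqref{doub} gives $N(2\ell)>LN(\ell)$ for all $\ell\in[\ell_0,r/C_L]$. Hence $N(r/C_L)\ge c_Lr^{-1}r^3$, which contradicts \eqref{poly}. So $N(\ell_0)\le C_L/\ell_0$. For bounded $r$ the lemma follows from \eqref{Fbound}.
\end{proof}

The next lemma says that, near one spin, the twisted propagator forgets the other spins.

\begin{lemma}\label{lem:unique}
Let $K\in\cU$ be planar with $m=0$, and let $\gamma$ be a half-line starting at the origin. There is at most one antisymmetric kernel $F$ with $D^\gamma F=1$ such that each column grows at most polynomially and has, outside a bounded set, a single valued $H$ which is bounded above on the sites.
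\end{lemma}
\begin{proof}
For a field $\psi$, let $n_j$ be the maximum of $|\psi|$ on $2^j\le|x|\le2^{j+1}$. We call $a=\limsup j^{-1}\log_2n_j$ the order of $\psi$. If $a$ is finite and $b>0$, there are arbitrarily large $i$ such that $n_i>0$ and
\begin{equation}\label{peak}
n_j\le n_i\,2^{a(j-i)+b|j-i|}\qquad\forall j\ge0
\end{equation}
(P\'olya peaks). Indeed, let $l\to\infty$ along a sequence realizing the limsup, and let $i$ be a maximizer of $j\mapsto\log_2n_j-aj-b|j-l|$. Suppose that $D^\gamma\psi=0$ outside a bounded set, with $H$ single valued. Then Lemma \ref{lem:limit}, applied to $\psi/n_i$ on the scales $2^i$, gives a non-constant harmonic function $h$ on $\RR^2\setminus\{0\}$, with $|\nabla h(z)|\le C|z|^{2a+2b}$ for $|z|\ge1$.

Every column of $F$ has order at most $-1/2$. Otherwise take $b<a+1/2$. By \eqref{peak}, $2^in_i^2\to\infty$, and at distance $2^i$ from the origin $|H|\le C+C\sum_{j\le i}2^jn_j^2\le C'2^in_i^2$. As $H$ is bounded above, so is $h$. But a harmonic function on the punctured plane which is bounded above is constant.

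Let $\mathcal Z$ be the space of the solutions of $D^\gamma\psi=0$ on $\ZZ^2$ of order at most $-1/2$. We show that $\dim\mathcal Z\le1$. If not, some non-zero $\psi\in\mathcal Z$ has $X(0,0)=0$. By Lemma \ref{lem:max}(1),(2), the maximum and the minimum of $H$ in a ball are then attained near its boundary. Since $H$ is not constant, $2^jn_j^2\ge c$ for large $j$, so the order is $-1/2$. Take $b=1/4$. The same two-sided principle shows that $h$ is bounded near the origin, hence harmonic on $\RR^2$. As $\nabla h\to0$ at infinity, $h$ is constant, a contradiction.

The difference of two kernels as in the statement has all its columns in $\mathcal Z$. It is antisymmetric and of rank at most one, so it vanishes.
\end{proof}

\subsection{The interpolation}
We consider the path of Lemma \ref{lem:path} with $m\ne0$, on an interval where it is analytic and uses only one family of diagonals.

\begin{lemma}\label{lem:diff}
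The function $u\mapsto\av{\sigma_A}_{K(u)}$ is Lipschitz. For almost every $u$ its derivative is $\sum_e\dot K_e\av{\sigma_A;\sigma_e}_{K(u)}$.
\end{lemma}
\begin{proof}
Let $K,K'$ be planar couplings with the same vanishing family of diagonals, not necessarily quasi-periodic, within $c|m|$ of $K(u)$ in the sup norm. For all such couplings $\|D^{-1}\|_{\ell^2}\le C\xi$. So, by \eqref{deriv} and \eqref{far}, $\av{\sigma_A;\sigma_e}$ decays exponentially in $\dist(e,A)$, uniformly. (If $\av{\sigma_A}=0$, it vanishes.) Let $K^{(n)}$ equal $K'$ in the box $\Lambda_n$ of radius $n$, and $K$ outside. By upper semicontinuity,
\[
\av{\sigma_A}_{K'}-\av{\sigma_A}_K\ge\limsup_n\int_0^1\sum_{e\subset\Lambda_n}(K'_e-K_e)\av{\sigma_A;\sigma_e}_{K+v(K^{(n)}-K)}\,dv .
\]
Exchanging $K$ and $K'$ shows that every correlation is Lipschitz for the sup norm, with a constant depending on $A$ and $m$. Now take $K=K(u)$ and $K'=K(u+u')$. By dominated convergence the right side is $u'\sum_e\dot K_e\av{\sigma_A;\sigma_e}+o(u')$, for both signs of $u'$. This identifies the derivative wherever it exists.
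\end{proof}

\begin{lemma}\label{lem:key}
Let $\mathcal S=\sum_e\dot K_e\av{\sigma_A;\sigma_e}/\av{\sigma_A}$, and assume $\av{\sigma_A}\ge\exp(-\xi^{\e/4})$.
\begin{enumerate}
\item $|\mathcal S|\le C|A|\,\|\dot K\|_{C^s}$.
\item Suppose that $K$ and $\dot K$ converge in $C^s$, that $m\to0$, that $|A|$ is fixed and that the distances between the points of $A$ diverge. Then $\mathcal S-\sum_{x\in A}\varpi(\theta_x)\to0$, where the continuous function $\varpi$ depends only on the limits of $K$ and $\dot K$.
\end{enumerate}
\end{lemma}
\begin{proof}
All the quantities below are linear in $\dot K$, so we assume $\|\dot K\|_{C^s}\le1$. By Lemma \ref{lem:R} the entries of $R$ are summable, so the traces converge absolutely and are cyclic. The kernels $DR$ and $RD$ are bounded, and
\begin{equation}\label{bisol}
(DR)(y,x)=(RD)(y,x)=0\qquad\text{if }\rho(x)\ge2\rho_0\text{ and }|y-x|\le\tfrac12\rho(x)^{1-\e}.
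\end{equation}

\emph{The effective derivative.} Let $j^*$ be the largest integer with $r_{j^*}\le\xi$. For $j\le j^*$ we return to the original variables, setting
\[
\tilde G_j=UG_j^mU^\top,\qquad\tilde Q_j=UQ_jU^{-1}=1-\tilde G_jD,\qquad B_j=\tilde Q_j^\top(U^{-1})^\top\dot\cD\,U^{-1}\tilde Q_j .
\]
By \eqref{Q}, $B_{j+1}=\tilde Q_{j+1}^\top B_j\tilde Q_{j+1}$. Since $D_*$ is constant along the path, $\dot V_j^m=(W_j^m)^\top\dot\cD\,W_j^m$. Since $m$ is constant too,
\[
U^\top B_jU=\frac d{du}\,P_j(V_j^m-mM_0)P_j .
\]
Only $V'$ varies here. Lemma \ref{lem:mass} and the Cauchy estimate give
\begin{equation}\label{B}
\|B_j\|_j\le Cr_j^{-1}2^{-\delta j/2}.
\end{equation}

\emph{The first scale.} By \eqref{deriv} and \eqref{Fbound}, $2\mathcal S-\Tr[\dot DR]$ is a sum of bounded terms, indexed by the bonds within distance $\rho_0$ of $A$. Moreover $B_0=\dot D+(\dot UU^{-1})^\top D+D\dot UU^{-1}$. By \eqref{bisol} and cyclicity,
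\begin{equation}\label{first}
2\mathcal S=\Tr[B_0R]+\sum_xO(\rho(x)^{-3}).
\end{equation}

\emph{One step.} Let $\varphi_0=1$. For $j\ge1$ let $\varphi_j$ be the function of $\rho(x)$ which is $0$ for $\rho\le r_j$, is $1$ for $\rho\ge2r_j$, and is affine in between. Put $\mathcal T_j=\Tr[\varphi_jB_jR]$. For $j<j^*$, writing $\varphi=\varphi_{j+1}$, $\tilde Q=\tilde Q_{j+1}$ and $\tilde G=\tilde G_{j+1}$, we have
\begin{equation}\label{step}
\mathcal T_j-\mathcal T_{j+1}=\Tr\big[(\varphi_j-\varphi)B_jR\big]-\Tr\big[[\varphi,\tilde Q^\top]B_j\tilde QR\big]+\Tr\big[\varphi B_j(R-\tilde QR\tilde Q^\top)\big].
\end{equation}
By Lemma \ref{lem:R}, the first term is at most
\[
C\|B_j\|_j\sum_{\rho(x)\le2r_{j+1}}\rho(x)^{-1+\e}\le C|A|\,r_j^{1+\e}\|B_j\|_j .
\]

In the second term, $|(B_j\tilde QR)(y,x)|\le C\|B_j\|_j\rho(x)^{-1+\e}$. The difference $\varphi(x)-\varphi(x+z)$ is at most $|z|/r_j$ in absolute value, and vanishes unless $\rho(x)$ or $\rho(x+z)$ is at most $2r_{j+1}$. Hence
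\[
\sum_x\rho(x)^{-1+\e}|\varphi(x)-\varphi(x+z)|\le C|A|\,r_j^\e|z| .
\]
As $\|\tilde Q\|_{j+1}\le C$, the second term is at most $C|A|\,r_j^\e2^j\|B_j\|_j$.

In the third term, $R-\tilde QR\tilde Q^\top=\tilde G(DR)+\tilde Q(RD)\tilde G$. Consider the diagonal entry at $x$. If $\rho(x)\ge4\rho_0$, then by \eqref{bisol} a non-zero contribution requires one of $B_j,\tilde G,\tilde Q$ to connect two sites at distance at least $c\rho(x)^{1-\e}$. So in all cases the entry is $O\big(2^j(2^j/\rho(x)^{1-\e})^p\big)$. Since $r_j^{1-\e}\ge2^{(1+\delta/4)j}$ and $p\delta\ge20$, the sum over $\rho(x)\ge r_j$ is $O(|A|2^{-j})$.

Using \eqref{B} and $r_j^\e\le2^{3\delta j/20}$, we conclude that
\begin{equation}\label{stepbound}
|\mathcal T_j-\mathcal T_{j+1}|\le C|A|2^{-\delta j/4}.
\end{equation}

\emph{The last scale.} By Lemma \ref{lem:R}, $\sum_x\sup_y|R(y,x)|\le C|A|\xi^{1+2\e}$. Since $\xi\asymp r_{j^*}$, \eqref{B} gives $|\mathcal T_{j^*}|\le C|A|2^{-\delta j^*/5}$. Together with \eqref{first} and \eqref{stepbound}, this proves (1).

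\emph{The limit.} We have written $2\mathcal S$ as the sum of the error in \eqref{first}, of the terms \eqref{step}, and of $\mathcal T_{j^*}$, which tends to zero. By \eqref{stepbound} it is enough to treat a fixed $j$. By the estimates above, the contribution of a site $x$ to the traces is $O_j(\rho(x)^{-3})$. So it is enough to treat a site at a fixed position relative to a point $x_0\in A$. Its contribution is a linear combination of bounded entries of $R$, or of $F^\gamma-G$, whose coefficients converge in $\ell^1$.

Pass to a subsequence along which $\theta_{x_0}$ converges, and move $x_0$ to the origin. Each given entry can be computed with a $\gamma$ which coincides, on larger and larger balls, with one of the four axis half-lines from the origin. By \eqref{poly} and Lemma \ref{lem:max}(3), every subsequential limit of $F^\gamma$ satisfies the hypotheses of Lemma \ref{lem:unique}. So $F^\gamma$ converges. The kernel $G$ also converges, by the expansion in the proof of Lemma \ref{lem:G}. The limits depend only on $\lim K$ and $\lim\theta_{x_0}$. This defines $\varpi$. As the convergence holds along every convergent sequence of phases, it is uniform and $\varpi$ is continuous.
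\end{proof}

\subsection{The decay of the spin correlations}
We prove items (2) and (3) of Theorem \ref{main}, using the properties of the homogeneous model collected in Appendix \ref{app}. By Lemma \ref{lem:normal}(1), the ratio $-\Pi(K(0))/(\beta-\beta_c)$ is $\asymp1$ and has a limit as $\beta\to\beta_c$.

Let $0<\mu\le\mu_0$ and $\hav{\sigma_A}_\beta>\exp(-\mu^{-\delta/50})$. Conditioning on all the spins outside a set of at least $|A|/4$ mutually non-adjacent points of $A$ gives $\hav{\sigma_A}_\beta\le e^{-c|A|}$. Hence $|A|\le C\mu^{-\delta/50}$. By Lemmas \ref{lem:diff} and \ref{lem:key},
\[
\Big|\frac d{du}\log\av{\sigma_A}_{K(u)}\Big|\le C|\lambda||A|
\]
for almost every $u$, as long as $\av{\sigma_A}_{K(u)}\ge\exp(-\xi^{\delta/40})$. For $\mu_0$ small, continuity shows that this condition holds on all of $[0,1]$. Integration gives \eqref{comp}. Lemma \ref{lem:key}(2) and dominated convergence give \eqref{ampl}, with $\zeta=\exp\int_0^1\varpi_u\,du$.

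By \eqref{hmag} and the Griffiths inequality, any fixed $A$ satisfies the condition in \eqref{comp} when $\beta-\beta_c$ is positive and small. As $\beta\downarrow\beta_c$, $\av{\sigma_A}_\beta$ converges to its critical value by right continuity. The same holds for $\hav{\sigma_A}_\beta$, because the critical homogeneous model has zero magnetization, hence a unique Gibbs state. The estimates are uniform in $\beta$, so item (2) holds at $\beta_c$ as well.

Equations \eqref{eta} and \eqref{mag} follow from \eqref{ampl}, \eqref{hcrit} and \eqref{hmag}. The norm in \eqref{hcrit} is a multiple of $|\cdot|_\lambda$ by Lemma \ref{lem:normal}(1).

Let finally $\beta<\beta_c$ and $\ell=\lceil C_1\xi\log\xi\rceil$. By \eqref{poly} and the Griffiths inequality, $\hav{\sigma_x\sigma_y}_\beta\ge\exp(-CC_1\log^2\xi)$ for $|x-y|_\infty\le\ell$. So \eqref{comp} applies to these pairs, and \eqref{hexp} gives the exponential bound for them. If $C_1$ is large, then $\sum_{|y-x|_\infty=\ell}\av{\sigma_x\sigma_y}_\beta\le e^{-c\ell/\xi}$ for all $x$. Iterating \eqref{simon} extends the exponential bound to all distances. For large $C_1$, the sites with $|x-y|_\infty>\ell$ contribute $O(1)$ to both susceptibilities. This proves \eqref{nu}.

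By \eqref{det}, the homogeneous determinant vanishes at an imaginary momentum of size $O(|m|)$. Hence the homogeneous $G$ cannot decay at a rate larger than $C|m|$. By \eqref{Fbound}, neither can $\hav{\sigma_0\sigma_y}_\beta$. By \eqref{simon}, this forces $\sum_{|y|_\infty=\ell}\hav{\sigma_0\sigma_y}_\beta\ge e^{-C\ell/\xi}$. For the $y$ giving the largest term, \eqref{comp} yields $\av{\sigma_x\sigma_{x+y}}_\beta\ge e^{-C'\ell/\xi}$ for every $x$. The Griffiths inequality gives the last claim of Theorem \ref{main}. \qed

\section{Relevance of rough disorder}

We prove Theorem \ref{sharp}. For an integer $C$, let $\mathcal E_C$ be the set of the $\phi$ which satisfy \eqref{ons} with this constant and with some $\beta_c(\phi)\in[2/C,C]$. It is enough to show that $\mathcal E_C$ is nowhere dense. Suppose that it is dense in an open ball $\mathcal B$, and fix $\phi\in\mathcal E_C\cap\mathcal B$.

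Choose $s<s'<\tau'<\tau(\Omega)$. There are arbitrarily large $n$ with $\dist(\Omega^\top n,\ZZ^2)\le|n|^{-\tau'}$. Put $a=|n|^{-s'}$. The function $a\cos(2\pi n\cdot\theta)$ tends to zero in $C^s$. So for large $n$ there is $\phi'\in\mathcal E_C$ such that both components of $\phi'-\phi$ are within $a/10$ of it. Let $\Lambda$ be the box of radius $\ell=\lfloor|n|^{\tau'}/20\rfloor$ around the origin. For a suitable $\theta$ we have $\lambda(\phi'-\phi)(\theta_x)\le-|\lambda|a/3$ on $\Lambda$. For another $\theta$ the same holds with $\phi$ and $\phi'$ exchanged.

We may therefore assume that $\beta_c(\phi')\le\beta_c(\phi)$, and take the first $\theta$. In $\Lambda$, the critical couplings of $\phi'$ are then smaller than those of $\phi$ at the inverse temperature $\beta_c(\phi)-ca$, with $c$ independent of $n$. By \eqref{simon}, monotonicity, and the second bound in \eqref{ons} for $\phi$, the critical correlation of $\phi'$ between the origin and a site adjacent to $\Lambda$ is at most $8\ell Ce^{-ca\ell/C}$. Since $a\ell\asymp\ell^{1-s'/\tau'}$, this contradicts the first bound in \eqref{ons} for $\phi'$ when $n$ is large. \qed

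\appendix
\section{The homogeneous model}\label{app}

Let $K$ be constant, planar and close to $K^0$. By reflection we may take $K_3=0$.

If $\Pi\le0$, the magnetization is given by the formula of Potts \cite{P,St}, see also \cite{Ba} and, for a proof on isoradial graphs, \cite{CIM}:
\begin{equation}\label{hmag}
\av{\sigma_0}^8=1-\frac{(1-t_0^2)^2(1-t_1^2)^2(1-t_2^2)^2}{16(1+t_0t_1t_2)(t_0+t_1t_2)(t_1+t_0t_2)(t_2+t_0t_1)} .
\end{equation}
The right side vanishes on the critical surface $\Pi=0$ and has non-zero gradient at $K^0$. So it is the product of $-\Pi$ and a positive analytic function.

If $\Pi=0$, the model is the critical Z-invariant model on an isoradial triangular or rectangular lattice. By \eqref{det}, $q_K$ is proportional to $\sum_l\sinh(2K_l)(k\cdot b_l)^2$, and the $\sinh2K_l$ are the cotangent weights of that lattice. So the norm $|\cdot|_K$ dual to $q_K$ is a multiple of the Euclidean norm of the isoradial embedding. By \cite[Theorem 1.1]{CIM},
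\begin{equation}\label{hcrit}
\av{\sigma_0\sigma_x}=(c_K+o(1))|x|_K^{-1/4},\qquad c_K>0 .
\end{equation}

If $\Pi>0$, then
\begin{equation}\label{hexp}
\av{\sigma_0\sigma_x}\le e^{-c\Pi|x|}.
\end{equation}
We recall the argument of Lis \cite{Lis}, in order to keep track of the rate. Let $\varrho$ be the norm of the antisymmetric $8\times8$ matrix $t^{1/2}(D^\circ)^{-1}t^{1/2}$. Its principal minors of even order are the products of the corresponding $t_l$. Hence $\varrho$ is the largest root of $\mathrm{Re}\prod_{l=0}^7(\varrho+\ii t_l)=0$, that is $\sum_{l=0}^7\arctan(t_l/\varrho)=\pi/2$. This says that $\Pi$ vanishes at the weights $t/\varrho$. Therefore $\varrho\le1-c\Pi$. In any box with free boundary conditions, and for any signs $t'_e=\pm t_e$, the Neumann series bounds the entries of $D_{t'}^{-1}(0,x)$ by $C\varrho^{|x|_\infty}/(1-\varrho)$.

Join an unused half-bond at $0$ to an unused half-bond at $x$ by a simple polygonal arc avoiding the other sites. Let $t'_e=-t_e$ on the bonds that the arc crosses an odd number of times, and $t'_e=t_e$ elsewhere. We apply \eqref{KW}, with crossings, to the graph enlarged by the arc. The terms linear in the weight of the arc show that $\Xi_t(\{0,x\})$ is $\pm\Xi_{t'}(\emptyset)$ times an entry of $D_{t'}^{-1}(0,x)$. Since $|\Xi_{t'}(\emptyset)|\le\Xi_t(\emptyset)$, the free correlation is at most $C\varrho^{|x|_\infty}/(1-\varrho)$. By \eqref{simon} the magnetization vanishes, so the free and the plus states coincide. Finally the inequality $\av{\sigma_0\sigma_x}^n\le\av{\sigma_0\sigma_{nx}}$ removes the prefactor.

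\end{document}
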